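# The supersymmetry gap in eleven dimensions: all backgrounds with more than 24 Killing spinors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a background of eleven-dimensional supergravity with more than 24 Killing spinors is locally either maximally supersymmetric or Michelson's plane wave with 26 Killing spinors. So the largest non-maximal amount of supersymmetry is 26, and exactly one local geometry attains it. The bound 26 follows for massless type IIA supergravity as well.

## 1. Introduction

Figueroa-O'Farrill and Papadopoulos introduced the orthogonal Plücker relations [1] in order to classify maximally supersymmetric supergravity backgrounds [2]. In eleven dimensions these have $N=32$ Killing spinors. Locally they are flat space, $AdS_4\times S^7$, $AdS_7\times S^4$ and the Kowalski-Glikman wave. The next question is the *supersymmetry gap problem*: how many Killing spinors can any other background have, and which backgrounds attain the maximum?

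The best previous results are these.

- Backgrounds with $N=31$ (Gran, Gutowski, Papadopoulos and Roest [3]) or $N=30$ (Gran, Gutowski and Papadopoulos [4]) are locally maximally supersymmetric.
- The same holds for $N>26$ if the four-form has rank at most 6 and Euclidean support (Di Bella, de Graaf and Santi [5], 2026).
- The largest known non-maximal value is $N=26$. It is attained by Michelson's wave [6], where $\mu\neq0$:
$$g=2dx^+dx^--\mu^2\Big(\sum_{i\le7}x_i^2+\tfrac14(x_8^2+x_9^2)\Big)(dx^+)^2+\sum_{i\le 9} dx_i^2,$$
$$F=\mu\,dx^+\wedge(-3dx^{123}+dx^{145}-dx^{167}-dx^{246}-dx^{257}-dx^{347}+dx^{356}).$$
Michelson found it to be unique within two families of symmetric plane waves.

The cases $N=25,27,28,29$ and uniqueness for $N=26$ remained open; see [4, §7] and [5, §1]. We settle all of them.

**Theorem.** *Let $(M,g,F)$ be a connected background of eleven-dimensional supergravity with $N\ge25$ linearly independent Killing spinors. Then it is locally isomorphic to one of the four maximally supersymmetric backgrounds or to Michelson's wave. In particular, if $M$ is simply connected, then $N=26$ or $N=32$.*

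The hypothesis is sharp, since there are other backgrounds with $N=24$ [7].

In type IIB, results of this kind come from homogeneity and the algebraic Killing spinor equation [8]. Eleven-dimensional supergravity has no algebraic Killing spinor equation, and our main idea is to produce one. We show that the Killing superalgebra either is semisimple modulo its centre or contains a central sum of squares (§3). The first alternative leads only to maximal supersymmetry (§4). In the second, centrality is an algebraic equation on all Killing spinors, and together with the Einstein equation it forces flatness or a parallel null vector (§5). We then apply the same dichotomy to a quotient superalgebra (§6).

The use of the isotropy generated by spinor bilinears follows [9]. The cone of odd squares is a standard tool in the theory of unitary Lie superalgebras [10, 11]. We do not use the results of [3, 4, 5].

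## 2. Preliminaries

### Conventions

The signature is $(-+\cdots+)$. We identify vectors with one-forms, and forms act on spinors by Clifford multiplication, with $v^2=g(v,v)$. Put $\Phi=F/12$. The Killing spinor equation and the Einstein equation are
$$\nabla_v\varepsilon=\beta_v\varepsilon,\qquad \beta_v=\tfrac12(v\Phi-3\Phi v)=-v\wedge\Phi+2\iota_v\Phi,$$
$$\mathrm{Ric}(u,v)=72\,g(\iota_u\Phi,\iota_v\Phi)-24\,g(u,v)\,g(\Phi,\Phi).\tag{1}$$

At a point $p$, let $V=T_pM$, let $S\cong\mathbb R^{32}$ be the spinor space, and let $S'\subset S$ be the $N$-dimensional space of values of Killing spinors. Let $R(u,v)$ be the spinor curvature of $\nabla$, which is a two-form for each $u,v$. The supercurvature
$$\mathcal R(u,v)=R(u,v)-(\nabla_u\beta)_v+(\nabla_v\beta)_u+[\beta_u,\beta_v]\tag{2}$$
annihilates $S'$.

The invariant symplectic form on $S$ satisfies $\langle vs,t\rangle=-\langle s,vt\rangle$. For a form $\omega$, the pairing $\langle s,\omega t\rangle$ is symmetric in degrees $1,2,5,6$ and skew in degrees $0,3,4$. Define $\kappa$ by $g(\kappa(s,t),v)=\langle s,vt\rangle$. For $s\ne0$ the vector $\kappa(s,s)$ is nonzero, causal and future directed. For null $v\neq 0$, the form $\langle s,vs\rangle$ is semidefinite, and its kernel is the 16-dimensional space $\ker v$.

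### Quoted results

1. If $\mathcal R=0$, the background is locally one of the four maximally supersymmetric ones [2].
2. Let $\mathfrak g_1$ be the space of Killing spinors and $\mathfrak g_0$ the span of the fields $[\varepsilon,\varepsilon']=\kappa(\varepsilon,\varepsilon')$. These are Killing vectors preserving $F$. With $[K,\varepsilon]=\nabla_K\varepsilon+\frac14dK\cdot\varepsilon$, the space $\mathfrak g=\mathfrak g_0\oplus\mathfrak g_1$ is a Lie superalgebra. If $N>24$, then $\mathfrak g_0$ spans every tangent space [12]. (By [13], $N>16$ suffices.)
3. The stabiliser in $\mathfrak{so}(1,10)$ of a nonzero spinor has dimension 24 or 30 [14].
4. A simple complex Lie superalgebra whose odd part is a nonzero completely reducible module over the even part is called *classical*. By [15], these are:

| algebra | odd dimension |
|---|---|
| $\mathfrak{sl}(m\vert n)$ with $m>n$, and $\mathfrak{osp}(m\vert 2n)$ | $2mn$ |
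| $\mathfrak{psl}(n\vert n)$ | $2n^2$ |
| $P(n-1)$, $Q(n-1)$ | $n^2$, $n^2-1$ |
| $D(2,1;\alpha)$, $G(3)$, $F(4)$ | $8$, $14$, $16$ |

Let $\mathfrak h\subset\mathfrak g_0$ consist of the fields vanishing at $p$. It embeds in $\mathfrak{so}(V)=\Lambda^2V$ by $K\mapsto\frac14dK_p$. It preserves $S'$ and annihilates every $\mathfrak g_0$-invariant tensor at $p$.

### Null frames

Let $\xi$ be future null, let $n$ be null with $g(\xi,n)=1$, and put $V_0=\{\xi,n\}^\perp\cong\mathbb R^9$ and $\Delta=\ker n\subset S$. Then $S=\Delta\oplus\xi\Delta$ is a sum of two Lagrangian subspaces. We have $n\xi\psi=2\psi$ for $\psi\in\Delta$, and $\xi\wedge n$ acts as $-1$ on $\Delta$ and $+1$ on $\xi\Delta$.

The space $\Delta\cong\mathbb R^{16}$ is an irreducible Clifford module for $V_0$, with positive definite inner product $(\chi,\psi)=\langle\xi\psi,\chi\rangle$. Forms on $V_0$ of degree 1 or 4 act symmetrically, and those of degree 2 or 3 act skewly. A unit vector has two 8-dimensional eigenspaces. The group $\mathrm{Spin}(9)$ is transitive on the unit sphere of $\Delta$.

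### Linear algebra

We use the following consequence of invariance of domain twice.

$(\ast)$ *Suppose $j$-dimensional subspaces of a real vector space, $j\ge1$, depend continuously on a point of a $d$-manifold and meet pairwise in zero. Then the vector space has dimension at least $d+j$.*

Call a form *spatial* if its contraction with some timelike vector vanishes.

**Lemma 1.** *A nonzero two-form has rank at least 8 on $S$, and at least 16 if it is spatial. On $\Delta$, a nonzero two-form has rank at least 8 and a nonzero three-form has rank at least 4.*

*Proof.* Let $B$ be a two-form and $v$ a non-null vector. The vector $2\iota_vB=vB-Bv$ kills $\ker B\cap v\ker B$, which has codimension at most $2\operatorname{rk}B$. A nonzero vector has rank at least 16 on $S$ and is invertible if spacelike. This proves the claims about two-forms.

A three-form of rank 2 on $\Delta$ would be a multiple of $\chi\wedge\eta$ with $\chi,\eta$ orthonormal. Since three-forms are trace-orthogonal to two-forms, $\eta\perp\mathfrak{spin}(9)\chi$. This contradicts transitivity on the sphere. ∎

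A unit timelike vector $e_0$ gives $S$ a Euclidean metric for which $e_0$ is skew and the vectors of $e_0^\perp$ are symmetric. For endomorphisms of $S$ or $\Delta$, let $(A,B)$ be $\operatorname{tr}(A^TB)$ divided by the dimension, and put $|A|^2=(A,A)$. Clifford monomials of degree at most 5 on $S$, or at most 4 on $\Delta$, are orthonormal.

**Lemma 2.** *Let $B$ be a two-form on $e_0^\perp$ or on $V_0$. Let $A$ be an endomorphism of rank at most $r$ with $(A,B)=|B|^2$. Then $|A|^2\ge c|B|^2$, where*

- *(a) $c=1.63$ on $S$ with $r=6$;*
- *(b) $c=20/19$ on $S$ with $r=12$;*
- *(c) $c=1.17$ on $\Delta$ with $r=6$.*

*Proof.* If $P$ projects orthogonally onto the image of $A$, then $|B|^2=(A,PB)\le|A||PB|$. So it suffices to show $|PB|^2\le|B|^2/c$.

Write $B=\sum_{j=1}^m x_je_{2j-1}e_{2j}$ with $x_1\ge\dots\ge x_m\ge0$, where $m=5$ on $S$ and $m=4$ on $\Delta$. The singular values of $B$ are the $2^m$ numbers $|\pm x_1\pm\dots\pm x_m|$. The number $2^m|PB|^2$ is at most the sum of the $r$ largest of their squares.

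With $s=\sum x_j$, the six largest are $s$, $s-2x_m$ and $s-2x_{m-1}$, each twice. These three linear forms in $x$ have Gram matrix
$$\begin{pmatrix}m&m-2&m-2\\ m-2&m&m-4\\ m-2&m-4&m\end{pmatrix}.$$
Its largest eigenvalue is $(11+\sqrt{73})/2$ for $m=5$ and $4+2\sqrt2$ for $m=4$. Since $32/(11+\sqrt{73})>1.63$ and $8/(4+2\sqrt2)>1.17$, we obtain (a) and (c).

For (b), pair the 32 sign choices by flipping the sign of $x_1$. Each pair contributes at least $2x_1^2$ to the sum of squares. Removing 12 choices leaves at least four whole pairs, so $|B|^2-|PB|^2\ge x_1^2/4\ge|B|^2/20$. ∎

## 3. A dichotomy for real Lie superalgebras

Let $\mathfrak a$ be a finite-dimensional real Lie superalgebra with $\mathfrak a_0=[\mathfrak a_1,\mathfrak a_1]$. The ideal $\mathfrak z=\{x\in\mathfrak a_0:[x,\mathfrak a_1]=0\}$ is central. A *central sum of squares* is an element $\sum_{i=1}^r[s_i,s_i]\in\mathfrak z$, where $r\ge1$ and the $s_i$ are nonzero and odd.

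**Proposition 3.** *Suppose $\mathfrak a$ has no central sum of squares. Then $\mathfrak a_1=\bigoplus C_i$, where the $C_i$ are irreducible $\mathfrak a_0$-modules and $[C_i,C_j]=0$ for $i\ne j$. Moreover, $\mathfrak a/\mathfrak z$ is a direct sum of ideals with odd parts $C_i$, and their complexifications are classical simple.*

*Proof.* We first work in $\mathfrak a/\mathfrak z$. There the even part acts faithfully on $\mathfrak a_1$, and no nontrivial sum of squares vanishes.

Suppose $\mathfrak b$ is an ideal of the even part and all products of two of its elements act as zero. Then $\mathfrak b$ is abelian. For $b\in\mathfrak b$ and odd $t$ we get $0=[b,[b,[t,t]]]=2[bt,bt]$, so $bt=0$. Hence $\mathfrak b=0$.

Let $C\subset\mathfrak a_1$ be an irreducible submodule. Then $\mathfrak c=[C,C]$ is a nonzero ideal of the even part. The Jacobi identity $[[s,s],t]=-2[[s,t],s]$ gives $\mathfrak c\,\mathfrak a_1\subset C$. The previous paragraph, applied to the kernel of the action of $\mathfrak c$ on $C$, shows that this action is faithful.

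As an ideal of an irreducible linear Lie algebra, $\mathfrak c$ is reductive and acts semisimply on $C$. Its invariants in $C$ form a proper submodule, so they vanish. Hence $\mathfrak cC=C$ and $H^1(\mathfrak c,C)=0$, by Whitehead's lemma for reductive algebras. Since $\mathfrak c$ acts trivially on $\mathfrak a_1/C$, we get $\mathfrak a_1=C\oplus\mathfrak a_1^{\mathfrak c}$.

Thus every irreducible submodule has an invariant complement, and $\mathfrak a_1=\bigoplus C_i$ with $C_i$ irreducible. The ideal $\mathfrak c_i=[C_i,C_i]$ kills $C_l$ for $l\ne i$.

Fix $t\in C_j$ with $j\ne i$. For $l\ne i$, the map $C_i\to\operatorname{End}C_l$ given by $s\mapsto\operatorname{ad}[s,t]$ is $\mathfrak c_i$-equivariant, and $\mathfrak c_i$ acts trivially on its target. So it is zero. By symmetry $[C_i,C_j]$ also kills $C_l$ for $l\ne j$. Hence $[C_i,C_j]=0$ in $\mathfrak a/\mathfrak z$. The same equivariance argument, for the map $C_i\to\mathfrak z$ given by $s\mapsto[s,t]$, shows that $[C_i,C_j]=0$ in $\mathfrak a$.

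Each $\mathfrak c_i\oplus C_i$ is simple, because $\mathfrak c_i=[C_i,C_i]$ acts faithfully and irreducibly on $C_i$. If its complexification were not simple, it would itself be a complex superalgebra, and then $[s,s]+[is,is]=0$. ∎

From now on we assume $25\le N\le31$.

## 4. The case with no central sum of squares

**Lemma 4.** *If $S_1,S_2\subset S$ are nonzero subspaces and $\kappa(S_1,S_2)=0$, then $\dim S_1+\dim S_2\le23$.*

*Proof.* Put $d_i=\dim S_i$ and $j_i=\dim(S_i\cap\ker\xi)$ for null $\xi$. Null lines form a 9-sphere, and the kernels belonging to distinct lines meet in zero. Restrict to the dense open set on which both $j_i$ are minimal and neither $S_i$ lies in $\ker\xi$.

The images of $S_1$ and $S_2$ in $S/\ker\xi$ are orthogonal for a definite form, so
$$(d_1-j_1)+(d_2-j_2)\le16.$$
If $j_i>0$, then $d_i-j_i\ge9$ by $(\ast)$. So we may assume $j_2=0$.

Choose $\chi+\xi\psi\in S_2$ with $\chi\ne0$. Every $\xi\psi'\in S_1$ satisfies $\psi'\perp V_0\chi$, and $V_0\chi$ has dimension 9. Hence $j_1\le7$. ∎

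**Proposition 5.** *If $\mathfrak g$ has no central sum of squares, then $\mathcal R=0$.*

*Proof.* By Proposition 3 and Lemma 4, the real module $\mathfrak g_1$ is irreducible and $(\mathfrak g/\mathfrak z)_{\mathbb C}$ is classical simple. It is not $P(4)$, whose odd part has irreducible summands of unequal dimensions 10 and 15.

The algebra $\mathfrak h$ preserves the symplectic complement of $S'$, whose dimension is between 1 and 7. By quoted result 3, $\dim\mathfrak h\le37$, so $\dim\mathfrak g_0\le48$. In Kac's list only three algebras remain: $\mathfrak{sl}(5|3)$ and $\mathfrak{osp}(5|6)$ with $N=30$, and $\mathfrak{osp}(7|4)$ with $N=28$. (The next smallest candidate, $\mathfrak{sl}(7|2)$, has even dimension 52.)

**The cases with $N=30$.** Let $\mathfrak l\subset\mathfrak g_0$ be the simple Levi factor with complexification $\mathfrak{sl}_5$ or $\mathfrak{sp}_6$, respectively. The algebra $\mathfrak l\cap\mathfrak h$ acts tracelessly on the plane $S/S'$. Let $\mathfrak k$ be the kernel of this action. Then $\dim\mathfrak k\ge\dim\mathfrak l-11-3$, which is 10 or 7, respectively.

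Every nonzero eigenvalue on $S_{\mathbb C}$ of an element of $\mathfrak k$ has multiplicity divisible by 3 or 5, respectively. On the other hand, the eigenvalues have the form $\pm x_1\pm\dots\pm x_5$ with $x_j\in\mathbb C$. If the $x_j$ are not all zero, an extreme point of their convex hull is a nonzero eigenvalue whose multiplicity is a power of 2. Hence all elements of $\mathfrak k$ are nilpotent.

In Lorentzian signature this implies $\mathfrak k\subset\xi\wedge V_0$ for some null frame. So $\dim\mathfrak k\le9$, which excludes $\mathfrak{sl}(5|3)$. It also follows that all products of two elements of $\mathfrak k$ vanish on $S$. For $\mathfrak{osp}(5|6)$, the subspace $I=\mathfrak k\,\mathbb C^6$ is therefore isotropic, and $\mathfrak k_{\mathbb C}\subset\mathrm{Sym}^2I$. Then $\dim\mathfrak k\le6$, a contradiction.

**The case $\mathfrak{osp}(7|4)$.** The module $\mathbb C^7\otimes\mathbb C^4$ has no invariant symmetric form, so $\mathfrak z=0$. The module is real, so $\mathfrak g_0=\mathfrak{so}(k,7-k)\oplus\mathfrak{sp}(4,\mathbb R)$. The square of $x\otimes y$ vanishes when $x$ is null, so the first factor is the compact algebra $\mathfrak{so}(7)$. We have $\dim\mathfrak h=20$.

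The subalgebra $\mathfrak h\cap\mathfrak{so}(7)$ has dimension at least 10. It is therefore of type $G_2$ or contains a standard $\mathfrak{so}(5)$. Such an $\mathfrak{so}(5)$ would act trivially on $S/S'\cong\mathbb R^4$. A rotation in one plane of $\mathbb R^7$ would then be a spatial two-form of rank 8 on $S$, contrary to Lemma 1. So $\mathfrak h\cap\mathfrak{so}(7)=\mathrm{Lie}(G_2)$ at every point.

Let $V_7$ be the tangent space to the $\mathfrak{so}(7)$-orbit. It is the 7-dimensional irreducible $G_2$-module, hence spacelike. Put $V_4=V_7^\perp$. The 6-dimensional complementary ideal of $\mathrm{Lie}(G_2)$ in $\mathfrak h$ centralises it, so it is $\mathfrak{so}(V_4)$.

The space $V\otimes V_4\otimes V_7$ has no $\mathfrak h$-invariants. So the $\mathfrak g_0$-invariant splitting $V_4\oplus V_7$ is parallel, and $\nabla K$ preserves it for every $K\in\mathfrak g_0$. Invariance also gives $\Phi=a\nu+b\Psi$, where $a,b$ are constants, $\nu$ is the volume form of $V_4$, and $\Psi$ is the coassociative four-form.

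For unit $u\in V_4$, unit $v\in V_7$ and a Killing spinor $\varepsilon$ with value $s$,
$$0=g(\nabla_u\kappa(\varepsilon,\varepsilon),v)=2\langle s,v\beta_us\rangle=2b\langle s,(u\wedge v\wedge\Psi)s\rangle.$$
In a suitable basis, $v\wedge\Psi=\pm v(e_{1234}+e_{1256}+e_{3456})$. A sum of three commuting involutions is invertible. So the symmetric form defined by $u\wedge v\wedge\Psi$ is nondegenerate and cannot vanish on the 28-dimensional space $S'$. Hence $b=0$.

Now $\Phi$ is parallel, with $\beta_u=2au\nu$ on $V_4$ and $\beta_v=-av\nu$ on $V_7$. All commutators of these operators are two-forms. By (2), every value of $\mathcal R$ is a two-form killing $S'$, and so vanishes by Lemma 1. ∎

## 5. A central sum of squares

Suppose now that $\xi=\sum_i\kappa(\varepsilon_i,\varepsilon_i)$ is a central sum of squares in $\mathfrak g$. It is a nowhere vanishing causal Killing vector. Its length is $\mathfrak g_0$-invariant, hence constant. Put $B=\frac14d\xi$. Then $\iota_\xi B=0$, and Bochner's formula gives
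$$\mathrm{Ric}(\xi,\xi)=8\,g(B,B).\tag{3}$$
Centrality says that
$$\mathcal A=B-\xi\wedge\Phi+2\iota_\xi\Phi\quad\text{annihilates }S'.\tag{4}$$

**Proposition 6.** *If $\xi$ is timelike, then $F=0$ and $M$ is flat.*

*Proof.* Normalise $\xi$ to unit length and take $e_0=\xi$. Write $\Phi=\xi\wedge\alpha+G$, where $\alpha$ and $G$ are forms on $\xi^\perp$. By (1) and (3),
$$|B|^2=6|\alpha|^2+3|G|^2.$$
The operator $\mathcal A=B-\xi G-2\alpha$ is skew and has rank at most 7, hence at most 6. So $\frac12(\mathcal A+\xi\mathcal A\xi^{-1})=B-\xi G$ has rank at most 12. Lemma 2(b) gives $|G|^2\ge|B|^2/19$. Therefore
$$|\mathcal A|^2=|B|^2+|G|^2+4|\alpha|^2=\tfrac53|B|^2-|G|^2\le\tfrac{92}{57}|B|^2.$$
Since $92/57<1.62$, Lemma 2(a) forces $B=0$, and hence $\Phi=0$. This holds at every point. So $\mathcal R=R$, which vanishes by Lemma 1. ∎

Suppose next that $\xi$ is null, and choose a null frame at $p$. Define
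$$E_+=\{\psi\in\Delta:\xi\psi\in S'\},\qquad E=\text{the projection of }S'\text{ to }\Delta,\qquad U=E\cap E_+.$$
Then $\dim E+\dim E_+=N$, so all three spaces have dimension at least 9.

**Proposition 7.** *If $\xi$ is null, then it is parallel and $\Phi=\xi\wedge\theta$ with $\theta\in\Lambda^3V_0$.*

*Proof.* In terms of forms on $V_0$, write
$$\Phi=n\wedge\alpha+\xi\wedge n\wedge\omega+G+\xi\wedge\theta,\qquad B=b+\xi\wedge c.$$

*Step 1: $b=\alpha=0$.* We have
$$\mathcal A=b+(2-\xi\wedge n)\alpha-\xi(G+2\omega-c).$$
In particular $\mathcal A\xi\psi=\xi(b-\alpha)\psi$. So the skew operator $b-\alpha$ kills $E_+$ and has rank at most 6. By (1) and (3), $|b|^2=9|\alpha|^2$, so $|b-\alpha|^2=\frac{10}9|b|^2$. Lemma 2(c) gives $b=\alpha=0$.

*Step 2: two operators.* Put $L_\pm=G\pm(2\omega-c)$. By (4), $L_+E=0$. Direct computation gives
$$\nabla_n\xi=2c,\qquad\beta_n\xi\psi=2(2\omega-G)\psi-3\xi\theta\psi.\tag{5}$$
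The null vector $\xi$ is a sum of future causal vectors, so it is orthogonal to each of them. Hence $\xi\varepsilon_1=0$ everywhere. Write $\varepsilon_1(p)=\xi\psi_1$, with $0\neq\psi_1\in E_+$. Differentiating $\xi\varepsilon_1=0$ along $n$ and using (5), we get $L_-\psi_1=0$.

*Step 3: null rotations.* Let $Y=\{y\in V_0:\xi\wedge y\in\mathfrak h\}$. For $\psi,\psi'\in E_+$, take the Killing spinors $\varepsilon,\varepsilon'$ with values $\xi\psi,\xi\psi'$. The field $K=\kappa(\varepsilon,\varepsilon')-2(\psi,\psi')\xi$ vanishes at $p$.

Since $K$ commutes with $\xi$, we have $\nabla_\xi K=0$ at $p$. For $u,v\in V_0$ we have $g(\nabla_uK,v)=0$, because $b=0$ and $\beta_u$ preserves $\xi\Delta$. So $dK_p\in\xi\wedge Y$. By (5),
$$g(\nabla_nK,v)=-2(v\psi,L_-\psi')-2(v\psi',L_-\psi).$$
Consequently
$$(v\psi,L_-\psi')+(v\psi',L_-\psi)=0\qquad(v\in V_0\cap Y^\perp,\ \psi,\psi'\in E_+).\tag{6}$$

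On $U$ we have $L_-=-2(2\omega-c)$. For $v\perp Y$, equation (6) then says that the quadratic form of $2\iota_v\omega-g(v,c)$ vanishes on $U$. But $U$ meets both eigenspaces of every unit vector, so $g(v,c)=0$. This proves $c\in Y$.

*Step 4: $c=0$.* Suppose $c\neq0$, and let $y\in Y$ be any unit vector. Invariance of $\Phi$ gives
$$0=[\xi y,\Phi]=2\xi(\iota_yG-y\wedge\omega).$$
Applying $y\wedge\iota_y$ to $\iota_yG=y\wedge\omega$ shows that both sides vanish. So $G$ commutes with $y$, and $\omega=y\wedge z$ with $z\perp y$.

Let $c_\perp$ be the component of $c$ orthogonal to $y$. The two blocks of $L_+$ that exchange the eigenspaces of $y$ are Clifford multiplication by $-(c_\perp\pm2z)$. Each has rank 8 unless the vector vanishes, while $\operatorname{rk}L_+\le7$. So $z=c_\perp=0$. Thus $\omega=0$ and $Y=\mathbb Rc$.

Now take $\psi'=\psi_1$ and $\psi\in U$ in (6). We find that $cU$ is orthogonal to $\{v\psi_1:v\perp c\}$. These subspaces of $\mathbb R^{16}$ have dimensions at least 9 and exactly 8, a contradiction.

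So $B=0$ at every point, and $\xi$ is parallel. Finally, (1) gives
$$0=\mathrm{Ric}(\xi,n)=-48|\omega|^2-24|G|^2,$$
so $\omega=G=0$. ∎

## 6. The case of a parallel null vector

### 6.1 The supercurvature

For $v\in V_0$ put $\Omega_v=3\theta v+v\theta$. We now have
$$\beta_\xi=0,\qquad\beta_v(\chi+\xi\psi)=-\tfrac12\xi\Omega_v\chi,\qquad\beta_n(\chi+\xi\psi)=\theta\chi-3\xi\theta\psi.$$
Write $\nabla_w\Phi=\xi\wedge\theta_w$ with $\theta_w\in\Lambda^3V_0$, and put $\theta'=\theta_n$. Since $\xi$ is parallel and preserves $F$, we have $\theta_\xi=0$, $\mathcal R(\xi,\cdot)=0$ and
$$R(n,v)=r_v+\tfrac12\xi\wedge Hv,\qquad r_v\in\Lambda^2V_0.$$
Here $H$ is a symmetric endomorphism of $V_0$, and by (1)
$$\operatorname{tr}H=\mathrm{Ric}(n,n)=72|\theta|^2.\tag{7}$$
Substitution in (2) gives
$$\mathcal R(n,v)(\chi+\xi\psi)=(r_v+\theta_v)\chi+\xi\big((r_v-3\theta_v)\psi+\tfrac12T_v\chi\big),$$
where
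$$T_v=Hv+v\theta'+3\theta'v+9\theta^2v+6\theta v\theta+v\theta^2.\tag{8}$$

Thus $r_v+\theta_v$ kills $E$ and $r_v-3\theta_v$ kills $E_+$. So $r_v$ kills $U$, and $r_v=0$ by Lemma 1. Then $\theta_v$ kills both $E$ and $E_+$. One of these has dimension at least 13, so $\theta_v=0$ by Lemma 1. For $u,v\in V_0$ it follows that $\mathcal R(u,v)=R(u,v)$, and this also vanishes by Lemma 1.

The only remaining part of $\mathcal R$ is $T$, and
$$T_v\chi=0\qquad(v\in V_0,\ \chi\in E).\tag{9}$$
Pair (9) with $v\chi$. The terms containing the skew operator $\theta'$ drop out, leaving
$$g(Hv,v)\,|\chi|^2=|\Omega_v\chi|^2\qquad(\chi\in E).\tag{10}$$

By local homogeneity, if $T=0$ at $p$ then $\mathcal R=0$ everywhere. In particular we may assume $9\le\dim E\le15$.

**Lemma 8.** *If $\theta$ is decomposable or zero, and $\theta'=0$, then $T=0$.*

*Proof.* Let $\theta=a\tau$, where $\tau$ is the unit volume form of a three-plane. Split $v=v_\parallel+v_\perp$ with respect to that plane. Then $\Omega_v=a\tau(4v_\parallel+2v_\perp)$, so (10) gives $Hv=a^2(16v_\parallel+4v_\perp)$. The last three terms of (8) add up to the negative of this. ∎

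### 6.2 A quotient superalgebra

Every $K\in\mathfrak g_0$ satisfies $\nabla_\xi K=0$. So $t_K=g(K,\xi)$ is constant, and $t$ vanishes on commutators of even elements.

Let $-X_K$ be the $\Lambda^2V_0$-component of $\frac14dK_p$. The field $K$ acts on $S'$ by $\beta_{K_p}+\frac14dK_p$. This operator preserves $\xi\Delta$ and induces the skew operator $t_K\theta-X_K$ on $E$. Invariance of $F$ reads
$$t_K\theta'=[X_K,\theta].\tag{11}$$

Let $\mathfrak n_1$ consist of the Killing spinors whose value at $p$ lies in $\xi\Delta$. Let $\mathfrak n_0$ consist of the $K$ with $t_K=0$ that act trivially on $E$. By Lemma 1, these are the $K$ with $t_K=0$ and $X_K=0$.

For $v\in V_0$, the operator $\beta_v$ kills $\xi\Delta$ and has its image in $\xi\Delta$. This gives $[\mathfrak n_1,\mathfrak g_1]\subset\mathfrak n_0$, so $\mathfrak n=\mathfrak n_0\oplus\mathfrak n_1$ is an ideal. The quotient $\mathfrak q=\mathfrak g/\mathfrak n$ has odd part $E$, and
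$$t_{[\chi,\chi]}=-|\chi|^2.$$
We apply the dichotomy of §3 to $\mathfrak q$.

### 6.3 If $\mathfrak q$ has no central sum of squares

In each simple summand of Proposition 3, the even part acts faithfully by skew operators, so it is compact. The sum of the squares of an orthonormal basis of $C_i$ is a nonzero central element of that even part. The classical algebras whose even part has nonzero centre are $\mathfrak{sl}(m|k)$ with $m>k$ and $\mathfrak{osp}(2|2k)$ with $k\geq2$. In particular, $\dim E\in\{10,12,14\}$.

Let $\mathfrak k$ be the semisimple part of $\mathfrak q_0$. The function $t$ vanishes on $\mathfrak k$, and a two-form is determined by its restriction to $E$ (Lemma 1). So $K\mapsto-X_K$ embeds $\mathfrak k$ in $\mathfrak{spin}(9)$. The image preserves $E$ and $E^\perp$, and commutes with $\theta$ by (11).

A summand $\mathfrak{sl}(m|1)$ or $\mathfrak{osp}(2|2k)$ contributes a factor $\mathfrak{su}(m)$ or $\mathfrak{sp}(k)$ to $\mathfrak k$. This factor contains an element of real rank 4 on $E$, so it acts nontrivially on $E^\perp$ by Lemma 1. If all summands were of these types, $\mathfrak k$ would embed in $\mathfrak{so}(E^\perp)$. This is impossible:

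- If $\dim E^\perp\le4$, there are at most two summands, each of type $\mathfrak{sl}(2|1)$. Then $\dim E\le8$.
- If $\dim E^\perp=6$, then $\mathfrak k$ is $\mathfrak{su}(5)$ or $\mathfrak{su}(3)\oplus\mathfrak{su}(2)$. Neither embeds in $\mathfrak{so}(6)$.

So some summand is $\mathfrak{sl}(m|k)$ with $m>k\ge2$. By dimension it is $\mathfrak{sl}(3|2)$, and it is the only summand. Thus $\dim E=12$, and $\mathfrak k=\mathfrak{su}(3)\oplus\mathfrak{so}(3)$ acts on $V_0=\mathbb R^6\oplus\mathbb R^3$ in the standard way.

Invariance gives $\theta=a\tau+\sigma$, where $\tau$ is the volume form of $\mathbb R^3$ and $\sigma$ is the real part of a $(3,0)$-form on $\mathbb R^6=\mathbb C^3$. In $\Delta_{\mathbb C}=\Lambda^\bullet\mathbb C^3\otimes\mathbb C^2$ we have $E_{\mathbb C}=(\Lambda^1\oplus\Lambda^2)\otimes\mathbb C^2$, since $E$ has no $\mathfrak{su}(3)$-invariants. The form $\sigma$ shifts degree by $\pm3$, so $\sigma E=0$.

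For unit $v\in\mathbb R^6$ and $\chi\in E$ we get $\Omega_v\chi=(2a\tau+3\sigma)v\chi$. Since $\tau$ and $\sigma$ anticommute, (10) becomes
$$g(Hv,v)|\chi|^2=4a^2|\chi|^2+9|\sigma v\chi|^2.$$
Taking $0\ne\chi\in E\cap vE$ gives $g(Hv,v)=4a^2$. Hence $\sigma vE=0$. The spaces $vE$ with $v\in\mathbb R^6$ span $\Delta$, because $\dim E^\perp<6$. So $\sigma=0$.

Finally, let $K\in\mathfrak q_0$ be the sum of the squares of an orthonormal basis of $E$. Then $t_K\ne0$, and $K$ commutes with $\mathfrak k$. By Lemma 1, so does $X_K$. Hence $X_K\in\Lambda^2\mathbb R^6$, which commutes with $\tau$, and (11) gives $\theta'=0$. By Lemma 8, $\mathcal R=0$.

### 6.4 If $\mathfrak q$ has a central sum of squares

Rescale that element to have $t=1$. We obtain a two-form $X$ with
$$\theta\chi=X\chi\quad(\chi\in E),\qquad\theta'=[X,\theta].\tag{12}$$
Define a skew endomorphism $A$ of $V_0$ by $Av=\iota_vX$, so that $vX=Xv+2Av$.

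**Lemma 9.** *There is $\rho\ge0$ such that $|X\chi|=\rho|\chi|$ on $E$ and $H=16\rho^2+12A^2$.*

*Proof.* Define quadratic forms on $E$ and $V_0$ by
$$f(\chi)=|X\chi|^2,\qquad q(v)=\tfrac1{16}\big(g(Hv,v)+12|Av|^2\big).$$
Put $e=\dim E$. For unit $v$ let $E_v=\{\chi\in E:v\chi=\chi\}$, which has dimension at least $e-8$.

For $\chi\in E_v$ we have $\Omega_v\chi=(3+v)X\chi$. The component of $X\chi$ in the $(-1)$-eigenspace of $v$ is $v(Av)\chi$. Hence $|\Omega_v\chi|^2=16f(\chi)-12|Av|^2|\chi|^2$, and (10) gives $f(\chi)=q(v)|\chi|^2$.

Define $h:\Delta\times\Delta\to V_0$ by $g(h(\chi,\eta),v)=(\chi,v\eta)$. For unit $\chi$, the vector $h(\chi,\chi)$ is the unique unit vector fixing $\chi$. (This is the Hopf map.) Thus
$$|\chi|^2f(\chi)=q(h(\chi,\chi))\qquad(\chi\in E).\tag{13}$$

Let $V_1,\dots,V_r$ be the eigenspaces of $q$, with eigenvalues $q_1<\dots<q_r$. We must show $r=1$.

If $v\in V_j$ is a unit vector, then by (13) every unit $\chi\in E_v$ is a critical point of $f$ on the unit sphere of $E$. So $E_v$ lies in the $q_j$-eigenspace $E^j$ of $f$. The spaces $E_v$ meet pairwise in zero, so $(\ast)$ gives
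$$\dim E^j\ge(\dim V_j-1)+(e-8).$$
Summing over $j$ gives $e\ge9+r(e-9)$. If $e\ge10$, this forces $r=1$.

Suppose $e=9$ and $r\ge2$. Then $E=\bigoplus E^j$ and $\dim E^j=\dim V_j$. These dimensions are at least 2, since $E^j\supset E_v\oplus E_{-v}$. So $m=\dim E^1$ satisfies $2\le m\le7$.

The forms $\tilde f=f-q_1|\cdot|^2$ and $\tilde q=q-q_1|\cdot|^2$ are positive semidefinite with kernels $E^1$ and $V_1$, and they still satisfy (13). Evaluate (13) at $\chi+t\eta$ with $\chi\in E^1$ and $\eta\in E$. Since $h(\chi,\chi)\in V_1$, the coefficient of $t^2$ gives
$$|\chi|^2\tilde f(\eta)=4\tilde q(h(\chi,\eta)).$$
We therefore have a norm-multiplicative bilinear map $\mathbb R^m\times\mathbb R^{9-m}\to\mathbb R^{9-m}$. By the Hurwitz–Radon theorem, $m$ is at most the Radon–Hurwitz number of $9-m$. For $m=2,\dots,7$ those numbers are $1,2,1,4,1,2$, a contradiction. ∎

If $\rho=0$, then $X=0$ by Lemma 1. Hence $H=0$, and $\theta=\theta'=0$ by (7) and (12). So $T=0$. Otherwise, rescale $\xi$ and $n$ by reciprocal constants so that $\rho=1$.

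Put $J=X+3\theta$, a skew operator on $\Delta$. By (12), $(\theta'+\theta^2)\chi=X^2\chi$ for $\chi\in E$. Use this and (12) in (8), and move $v$ to the right with $vX=Xv+2Av$. Equation (9) becomes
$$\big(J^2v+4J(Av)+16(v+A^2v)\big)\chi=0\qquad(\chi\in E).\tag{14}$$
So if $v$ is a complex eigenvector with $Av=iav$, then $vE_{\mathbb C}$ lies in the sum of the $i\lambda$-eigenspaces of $J$ for which
$$\lambda^2+4a\lambda=16(1-a^2).\tag{15}$$

Let $L=\ker(J^2+16)$. Since $\dim V_0$ is odd, $\ker A\ne0$. By (14), $(\ker A)E\subset L$, so $\dim L\ge9$.

If $A$ had an eigenvalue $ia$ with $a\notin\{0,\pm1\}$, then neither $4$ nor $-4$ would solve (15). A nonzero real vector $u$ in the corresponding plane would satisfy $uE\perp L$. This is impossible, as $9+9>16$. So in a suitable orthonormal basis
$$X=e_{12}+\dots+e_{2j-1,2j},\qquad 1\le j\le4.$$

If $j=2$, then $E$ meets the 8-dimensional kernel of $X$. If $j=4$, then $E$ meets a 10-dimensional subspace on which $|X\chi|\ge2|\chi|$. Both contradict Lemma 9, so $j=1$ or $j=3$. By (7) and Lemma 9,
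$$|\theta|^2=2-j/3.\tag{16}$$

**The case $j=3$.** Since $\dim E^\perp<9$, the space $V_0E$ spans $\Delta$. By (15), all eigenvalues of $J$ therefore lie in $\{0,\pm4i\}$. By (16), $|J|^2=|X|^2+9|\theta|^2=12$. So $L=\operatorname{im}J$ has dimension 12.

The space $L'=\ker(X^2+1)$ also has dimension 12, and $X^2=-9$ on its orthogonal complement. By Lemma 9, $E\subset L'$. The spaces $XE=JE$ and $(\ker A)E$ lie in $L\cap L'$.

We claim that they span $L'$. Otherwise take $0\ne w\in L'$ orthogonal to both. Then $Xw$ and $(\ker A)w$ lie in $L'\cap E^\perp$, which has dimension at most 3. But they span a 4-dimensional space: $\dim\ker A=3$, and $(Xw,vw)=0$ for $v\in\ker A$ because $vX$ is skew. This proves the claim, so $L=L'$.

Let $P'$ be the orthogonal projection onto $L'$. Then
$$3=(J,X)=(J,XP')\le|J|\,|XP'|=\sqrt{12}\sqrt{3/4}=3.$$
Equality gives $J=4XP'$. So $\theta=X$ on $L'$ and $\theta=-X/3$ on its complement. Evaluating on the joint eigenspaces of $e_{12},e_{34},e_{56}$ shows that
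$$\theta=e_{123456}=\pm e_{789}.$$
By (12), $\theta'=0$. Lemma 8 gives $\mathcal R=0$.

**The case $j=1$.** The skew operator $D=\theta-X$ kills $E$, so it has rank at most 6. By (16), $|D|^2=8/3$. Let $P$ project orthogonally onto its image. Then
$$1=-(D,X)=-(D,PX)\le|D|\,|PX|\le\sqrt{8/3}\,\sqrt{6/16}=1.$$
Equality shows that $\operatorname{rk}P=6$ and $D=-\frac83PX$. Since $D$ is skew, $P$ commutes with $X$. Thus
$$\theta=e_{12}\big(1-\tfrac83P\big),\qquad\theta'=0,\qquad J=4X(1-2P).\tag{17}$$

The space $E+XE$ lies in the 10-dimensional space $\ker P$. It has even dimension because $X^2=-1$, so it equals $\ker P$.

For $v\in\operatorname{span}(e_1,e_2)$ we have $Av=vX=-Xv$ and $A^2v=-v$. So (14) reads $3JDv\chi=0$. As $J$ is invertible, $vE\subset\ker P$. Hence $v$ preserves $\ker P=E+XE$, and so commutes with $P$.

Write $\Delta=\mathbb R^2\otimes\mathbb R^8$, where $e_1,e_2$ generate $\operatorname{End}\mathbb R^2$ and the group $\mathrm{Spin}(7)$ of $\ker A$ acts on $\mathbb R^8$. Then $P=1\otimes P_0$, where $P_0$ projects onto a three-plane. The group $\mathrm{Spin}(7)$ is transitive on orthonormal triples in $\mathbb R^8$, by the chain
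$$\mathrm{Spin}(7)/G_2=S^7,\qquad G_2/\mathrm{SU}(3)=S^6,\qquad\mathrm{SU}(3)/\mathrm{SU}(2)=S^5.$$
So (17) determines $\theta$ up to an isometry of $V_0$.

By Lemma 9, $H=4$ on $\operatorname{span}(e_1,e_2)$ and $H=16$ on its complement. This plane is exactly $\{v:\iota_v\theta=0\}$. Indeed, its vectors anticommute with $\theta$, and conversely $\iota_v\theta=0$ implies $g(Hv,v)=4|v|^2$ by (10). So $\theta$ determines $H$.

By local homogeneity these statements hold at every point. We have shown that $\nabla\xi=0$ and $\nabla F=0$, and that $\xi$ and $F$ determine the curvature algebraically. Hence $M$ is locally symmetric with parallel $F$. Its curvature and four-form at a point are unique up to a simultaneous linear isometry. Such a space is determined locally by these data, so this case contains at most one local geometry.

### 6.5 Proof of the Theorem

If $N=32$, then $\mathcal R=0$. For $25\le N\le31$, Propositions 5–7 and §§6.1–6.4 cover all possibilities. They give $\mathcal R=0$ except in the case $j=1$ of §6.4. When $\mathcal R=0$, the background is locally maximally supersymmetric by [2].

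The case $j=1$ contains at most one local geometry. Michelson's wave has 26 Killing spinors and $\mathcal R\ne0$, so it is that geometry.

In all five geometries the local Killing spinors form a locally constant sheaf. They therefore extend globally when $M$ is simply connected. ∎

## 7. Type IIA

**Corollary.** *A background of massless type IIA supergravity with more than 26 Killing spinors is locally Minkowski space. The bound is sharp.*

*Proof.* Locally, the background is the reduction of an eleven-dimensional one along an $F$-preserving Killing vector $K$. Its Killing spinors are the $K$-invariant Killing spinors of the lift. By the Theorem the lift is locally maximally supersymmetric, and $K$ acts on its 32 Killing spinors with rank at most 5. We show that this action is zero.

For flat space, this is Lemma 1.

For $AdS_4\times S^7$ and $AdS_7\times S^4$, the complexified action is that of $\mathfrak{so}_8\oplus\mathfrak{sp}_4$ on $\mathbb C^8\otimes\mathbb C^4$. The elements of rank at most 5 form a closed invariant cone. If this cone were nonzero, Borel's fixed point theorem would place a highest root vector of one factor in it. Those vectors have rank 8.

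For the Kowalski-Glikman wave, $\theta=a\tau$ with $a\ne0$. As in §6.2, the action is block triangular, with diagonal blocks $t_K\theta-X_K$ and $-3t_K\theta-X_K$. Their difference has rank at most 5, so $t_K=0$. Then $X_K=0$ by Lemma 1. The remaining block has the form $\tau x+y$ with $x,y\in V_0$. Suppose it is nonzero and has a kernel of dimension at least 11. Then $y\neq 0$, and $-y^{-1}\tau x$ is orthogonal with positive trace. But a product of five vectors is traceless on $\Delta$.

So the IIA background has 32 local Killing spinors, and it is flat by [2]. Michelson's IIA wave [6] has 26. ∎
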